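# The Limit Law of the Multivariate Kolmogorov–Smirnov Statistic in High Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting null distribution of the Kolmogorov–Smirnov statistic for $n$ observations whose dimension $d$ tends to infinity. Equivalently, we find the limit law of the star discrepancy of $n$ independent uniform points in $[0,1]^d$. The statistic is known to be of order $\sqrt d$, but the size and the law of its fluctuations have remained open. Under the condition $d^3(\log n)^2=o(n)$, we prove that the two one-sided statistics, centred but not rescaled, converge jointly to a normal pair with positive variance. The two-sided statistic has a skew-normal limit. The main step is a central limit theorem for the supremum of the $d$-parameter pinned Brownian sheet. It rests on a convexity property of Gaussian suprema and on the Parisi formula from spin glass theory.

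## 1 Introduction

The Kolmogorov–Smirnov test is a standard tool for checking the fit of a distribution. In one dimension, its limiting null distribution has been known since the 1930s. In higher dimensions no comparable formula is available, and basic questions arise. How large are the fluctuations of the statistic? Do they shrink as the dimension grows? Do they settle down to a fixed law?

We answer these questions in the limit of large dimension. For independent uniform points $U_1,\dots,U_n$ in $[0,1]^d$, the statistic is
$$
T_n=\sqrt n\sup_{t\in[0,1]^d}\Big|\frac1n\sum_{i=1}^n1(U_i\le t)-\prod_{j=1}^dt_j\Big|. \tag{1.1}
$$
In numerical integration, $T_n/\sqrt n$ is called the star discrepancy of the points. We show that there are deterministic numbers $a_d$ such that $T_n-a_d$ converges in distribution to the maximum of two jointly normal variables. In particular, the fluctuations are exactly of order one.

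For fixed $d$, the study of (1.1) goes back to Kiefer and Wolfowitz (1958) and Kiefer (1961). The limit as $n\to\infty$ is the supremum of the modulus of a pinned Brownian sheet, whose distribution has no known closed form for $d\ge2$. Adler and Brown (1986) and Hogan and Siegmund (1986) analysed its far tail. Justel, Peña and Zamar (1997) calibrated a multivariate test by simulation.

For growing $d$, the available results concern orders of magnitude. Heinrich, Novak, Wasilkowski and Woźniakowski (2001) showed that $T_n$ is at most of order $\sqrt d$, and Doerr (2014) gave the matching lower bound. Explicit constants can be found in Aistleitner and Hofer (2014), Gnewuch, Pasing and Weiß (2021) and Suzuki (2026).

High-dimensional central limit theorems allow one to replace such a maximum by a Gaussian maximum; see Chernozhukov, Chetverikov and Kato (2013), Gao and Zhang (2026) and Chernozhukov, Chetverikov, Kato and Koike (2026). They do not identify the law of that Gaussian maximum. Gaussian concentration bounds its fluctuations by a constant, whereas anti-concentration inequalities such as those of Chernozhukov, Chetverikov and Kato (2015) only reach the scale $d^{-1/2}$. To our knowledge, neither the true scale nor a limit law has been established.

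Our approach is related to the theory of mean-field spin glasses. Chen, Dey and Panchenko (2017) and Chen, Handschy and Lerman (2018) proved central limit theorems for the free energy and the ground state energy of mixed $p$-spin models with an external field. Their proofs go through disorder chaos. Our problem has unbounded spins and non-constant variance, and it requires the joint law of the maximum and the minimum. We treat it by bounding exponential moments of both signs, which avoids any analysis of chaos.

Section 2 describes the model and Section 3 states the results for the test. Section 4 contains the underlying Gaussian limit theorem. All proofs are in the Supplement.

## 2 The model

We observe independent vectors $X_1,\dots,X_n\in\mathbb R^d$ and test the hypothesis that they have a given distribution function $F_0$.

If $F_0$ is a product of continuous marginals, the coordinatewise probability integral transform maps $X_i$ to a point $U_i\in[0,1]^d$. Under the null hypothesis, the classical statistic $\sqrt n\sup|F_n-F_0|$ then equals (1.1). If $F_0$ is any distribution with a density, the Rosenblatt transform yields points $U_i$ to which (1.1) can be applied. In both cases, the null hypothesis gives the first of the following conditions.

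**(C1)** The points $U_1,\dots,U_n$ are independent and uniformly distributed on $[0,1]^d$.

**(C2)** The dimension $d=d_n$ satisfies $d\to\infty$ and $d^3(\log n)^2/n\to0$.

We write $v(t)=\prod_jt_j$. Inequalities and minima of vectors are taken coordinatewise.

## 3 The Kolmogorov–Smirnov test

### 3.1 Construction of the test statistics

Let $\mathbb G_n(t)=n^{-1/2}\sum_i\{1(U_i\le t)-v(t)\}$. The one-sided and two-sided statistics are
$$
T_n^\pm=\sup_t\{\pm\mathbb G_n(t)\},\qquad T_n=\max\{T_n^+,T_n^-\}.
$$

### 3.2 The test procedure

Let $\mathbb B$ be the Brownian sheet on $[0,1]^d$, which has covariance $v(t\wedge t')$. The pinned sheet is $\mathbb G(t)=\mathbb B(t)-v(t)\mathbb B(1,\dots,1)$. Define
$$
M_d^\pm=\sup_t\{\pm\mathbb G(t)\},\qquad a_d=\mathbb EM_d^+=\mathbb EM_d^-.
$$
For $\alpha\in(0,1)$, the test rejects if $T_n$ exceeds the $(1-\alpha)$-quantile $q_d(\alpha)$ of $\max\{M_d^+,M_d^-\}$.

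### 3.3 Theoretical properties of the test

Our main result is the following.

**Theorem 3.1.** *There are absolute constants $\sigma>0$ and $\rho\in[-1,1)$ such that, under (C1) and (C2),*
$$
(T_n^+-a_d,\;T_n^--a_d)\ \xrightarrow{\ \mathcal D\ }\ N\left(0,\ \sigma^2\begin{pmatrix}1&\rho\\ \rho&1\end{pmatrix}\right).
$$
*Moreover, $\sup_x|\mathbb P(T_n-a_d\le x)-\mathbb P(T\le x)|\to0$, where*
$$
T=\sigma\Big(\sqrt{\tfrac{1+\rho}2}\,N_1+\sqrt{\tfrac{1-\rho}2}\,|N_2|\Big)
$$
*and $N_1,N_2$ are independent standard normal variables.*

Since $\rho<1$, the variable $T$ has positive skewness. The one-sided statistics are therefore asymptotically normal, while the two-sided statistic is not.

The proof has two parts. We first show that $(T_n^+,T_n^-)$ and $(M_d^+,M_d^-)$ are close in law on the scale of constants. We then show that the Gaussian pair does not concentrate on a smaller scale, and we identify its limit.

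Pairing a Gaussian approximation with anti-concentration is an established way to justify Gaussian critical values; see Chernozhukov et al. (2013) and Khismatullina and Vogt (2019). Here the second part also describes those critical values.

**Proposition 3.1.** *Let (C1) and (C2) hold, and let $c_\alpha$ be the $(1-\alpha)$-quantile of $T$. Then*
$$
q_d(\alpha)=a_d+c_\alpha+o(1),\qquad \mathbb P\big(T_n>q_d(\alpha)\big)\to\alpha .
$$
*Furthermore, for every $\delta>0$,*
$$
\limsup_n\ \sup_x\ \mathbb P(|T_n-x|\le\delta)\le 2\delta/\sigma .
$$

Asymptotically, the dimension thus enters the critical values at all levels through the single number $a_d$.

**Remark 3.1.** We do not obtain closed formulas for $\sigma$ and $\rho$, or an expansion of $a_d$ with error $o(1)$. We also do not claim that the growth condition in (C2) is the weakest possible.

## 4 The supremum of the pinned Brownian sheet

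### 4.1 The limit theorem

**Theorem 4.1.** *As $d\to\infty$, the pair $(M_d^+-a_d,\,M_d^--a_d)$ converges in distribution to a centred normal pair with common variance $\sigma^2>0$ and correlation $\rho<1$. Its covariance matrix converges as well, and $a_d=O(\sqrt d)$.*

The link with spin glasses comes from a change of variables. For $s\in[0,\infty)^d$, put $t_j=e^{-s_j/d}$ and $\bar s=d^{-1}\sum_js_j$. Then $v(t)=e^{-\bar s}$, and the field $H(s)=e^{\bar s/2}\,\mathbb B(t)$ satisfies
$$
\operatorname{Cov}\big(H(s),H(s')\big)=e^{-\delta(s,s')},\qquad \delta(s,s')=\frac1{2d}\sum_{j=1}^d|s_j-s_j'|. \tag{4.1}
$$
This covariance is a convex function of an average over coordinates, so the Parisi formula applies. That formula is only accurate to $o(\sqrt d)$, however. The next result lets us pass from the scale $\sqrt d$ to the scale of constants.

### 4.2 A normality criterion for Gaussian suprema

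We call $F$ a *Gaussian supremum* if $F=\sup_i(Z_i+c_i)$ and $\mathbb EF<\infty$. Here $(Z_i)$ is a countable centred Gaussian family with variances at most one, and the $c_i$ are constants. For $u\neq0$, set
$$
K_F(u)=u^{-2}\log\mathbb Ee^{u(F-\mathbb EF)}-\tfrac12\operatorname{Var}(F).
$$
This function vanishes if $F$ is normal.

**Proposition 4.1.**

*(i) If $F$ is a Gaussian supremum, then $K_F$ is non-decreasing on $\mathbb R\setminus\{0\}$, and $K_F(-u)\le0\le K_F(u)$ for $u>0$.*

*(ii) Let $F_1,\dots,F_k$ be Gaussian suprema of jointly Gaussian families. Suppose that, for some $u>0$ and $0<\varepsilon<1/4$,*
$$
K_{F_i}(u)-K_{F_i}(-u)\le\varepsilon^4\qquad\text{for all }i.
$$
*Then $|K_F(\varepsilon u)|\le5\varepsilon$ for every $F=\sum_ic_iF_i$ with $\sum_i|c_i|\le1$.*

Part (i) follows from a convexity theorem of W.-K. Chen (2023), who applied it to the Sherrington–Kirkpatrick model. We include a short proof.

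Part (ii) implies that marginal asymptotic normality of Gaussian suprema forces joint asymptotic normality. Peccati and Tudor (2005) proved a statement of this kind for multiple Wiener integrals.

---

# Supplement

The letter $C$ stands for constants that do not depend on $n$ or $d$. Suprema of continuous fields are taken over countable dense sets. We use three classical facts.

- *Concentration.* A Gaussian supremum $F$ satisfies $\operatorname{Var}(F)\le1$ and $\mathbb P(|F-\mathbb EF|>x)\le2e^{-x^2/2}$.
- *Slepian's inequality.* Let $Z,Z'$ be centred Gaussian families with equal variances and $\mathbb EZ_iZ_j\le\mathbb EZ_i'Z_j'$. Then $\mathbb P(Z_i\le c_i\ \forall i)\le\mathbb P(Z_i'\le c_i\ \forall i)$.
- *The Sudakov–Fernique inequality.* If $\mathbb E(Z_i-Z_j)^2\le\mathbb E(Z_i'-Z_j')^2$ for centred Gaussian families, then $\mathbb E\sup_i(Z_i+c_i)\le\mathbb E\sup_i(Z_i'+c_i)$.

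## S.1 Proofs of the results from Section 3

This section relies on Theorem 4.1, which is proved independently in Section S.2.

### Auxiliary results using Gaussian approximation

**Proposition S.1.** *Assume (C1) and (C2). If $g:\mathbb R^2\to\mathbb R$ is bounded with bounded continuous derivatives up to order three, then*
$$
\mathbb Eg(T_n^+-a_d,\,T_n^--a_d)-\mathbb Eg(M_d^+-a_d,\,M_d^--a_d)\to0 .
$$

**Proof.** We use smooth maxima and interpolation, as in Chernozhukov et al. (2013).

*Step 1.* Let $\mathcal T$ be the grid of mesh $1/(dn)$ in $[0,1]^d$. The lower and upper grid neighbours of any point give boxes whose volumes differ by at most $1/n$. Restricting to $\mathcal T$ therefore changes $T_n^\pm$ by at most $n^{-1/2}$.

Let $\underline t$ be the lower grid neighbour of $t$. The process $\mathbb G(t)-\mathbb G(\underline t)$ has standard deviations at most $n^{-1/2}$. For $\epsilon\le n^{-1/2}$, its $\epsilon$-covering number in $L^2$ is at most $(Cd/\epsilon^2)^d$. By Dudley's entropy bound, restricting to $\mathcal T$ changes $M_d^\pm$ by $O(\sqrt{d\log(dn)/n})=o(1)$ in $L^1$.

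Fix $\eta\in(0,1)$ and set $\beta=\eta^{-1}\log|\mathcal T|$. For $z\in\mathbb R^{\mathcal T}$, define
$$
\psi^\pm(z)=\beta^{-1}\log\sum_{t\in\mathcal T}e^{\pm\beta z_t},\qquad \Phi(z)=g\big(\psi^+(z)-a_d,\ \psi^-(z)-a_d\big).
$$
The functions $\psi^\pm$ are within $\eta$ of the corresponding maxima. It is thus enough to prove that $\mathbb E\Phi(\mathbb G_n)-\mathbb E\Phi(\mathbb G)\to0$ for each $\eta$.

*Step 2.* Let $p_z^\pm$ be the probability vector proportional to $(e^{\pm\beta z_t})_t$, and put
$$
V_z^\pm(y)=\tfrac12\sum_{t,t'}p_z^\pm(t)\,p_z^\pm(t')\,(y_t-y_{t'})^2 .
$$
Up to sign, the $k$-th derivative of $\psi^\pm$ is $\beta^{k-1}$ times a joint cumulant under $p_z^\pm$. Hence, for $\|y\|_\infty,\|y'\|_\infty\le1$,
$$
|D^3\Phi(z)[y,y,y']|\le C\big\{\beta+\beta^2V_z^+(y)+\beta^2V_z^-(y)\big\}. \tag{S.1}
$$
Since $\beta/\sqrt n\to0$, moving $z$ by $n^{-1/2}$ in the supremum norm changes $V_z^\pm(y)$ by a bounded factor.

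Let $Y_i=(1(U_i\le t)-v(t))_{t\in\mathcal T}$. Take $\mathbb G$ and a copy $Y$ of $Y_1$ independent of each other and of the data. Set
$$
Z=\sqrt\theta\,\mathbb G_n+\sqrt{1-\theta}\,\mathbb G,\qquad Z^i=Z-\sqrt{\theta/n}\,Y_i .
$$
The vectors $Y$ and $\mathbb G$ have the same covariance, so Gaussian integration by parts gives
$$
\frac{d}{d\theta}\mathbb E\Phi(Z)=\frac12\sum_{i=1}^n\Big\{\frac{\mathbb ED\Phi(Z)[Y_i]}{\sqrt{\theta n}}-\frac{\mathbb ED^2\Phi(Z)[Y,Y]}n\Big\}.
$$
Expand both terms around $Z^i$. The first-order term has mean zero and the second-order terms cancel. By (S.1) and the independence of $Y_i$ and $Z^i$,
$$
\Big|\frac d{d\theta}\mathbb E\Phi(Z)\Big|\le\frac C{\sqrt n}\big\{\beta+\beta^2\,\mathbb EV_Z^+(Y)+\beta^2\,\mathbb EV_Z^-(Y)\big\}.
$$
A second integration by parts shows that
$$
\beta\sqrt{1-\theta}\ \mathbb EV_Z^\pm(Y)=\mathbb E\sum_tp_Z^\pm(t)\{\pm\mathbb G(t)\}\le a_d\le C\sqrt d .
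$$
Integrating over $\theta\in(0,1)$ bounds the total error by $C\beta\sqrt{d/n}$. This is $O(\eta^{-1}d^{3/2}n^{-1/2}\log n)$, which tends to zero by (C2). ∎

### Proof of Theorem 3.1 and Proposition 3.1

Proposition S.1 and Theorem 4.1 give convergence to the stated normal pair $(Z^+,Z^-)$. We have
$$
\max\{Z^+,Z^-\}=\tfrac12(Z^++Z^-)+\tfrac12|Z^+-Z^-|,
$$
and the two summands are independent. The maximum therefore has the law of $T$.

Its density is at most the sum of the two marginal densities, hence at most $1/\sigma$. Pólya's theorem now gives uniform convergence of the distribution functions, and the bound $2\delta/\sigma$ follows.

The same convergence holds for $\max\{M_d^+,M_d^-\}-a_d$. The distribution function of $T$ is strictly increasing at $c_\alpha$, so $q_d(\alpha)-a_d\to c_\alpha$. This also gives the asymptotic level. ∎

## S.2 Proofs of the results from Section 4

### Proof of Proposition 4.1

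Approximate each supremum by finite maxima. By concentration, all moments and exponential moments converge. We may therefore work with $1$-Lipschitz functions $F$ of $B_1$, where $B$ is a standard Brownian motion in $\mathbb R^N$ with filtration $(\mathcal F_\tau)$. Gaussian suprema correspond to convex $F$.

For progressively measurable processes, write $\langle a,b\rangle=\mathbb E\int_0^1a_\tau\cdot b_\tau\,d\tau$, and let $\|\cdot\|$ be the associated norm. The variational formula of Borell (2000) states that, for Lipschitz $f$,
$$
\log\mathbb Ee^{f(B_1)}=\sup_{\|b\|<\infty}\Big\{\mathbb Ef\Big(B_1+\int_0^1b_\tau\,d\tau\Big)-\frac12\|b\|^2\Big\}. \tag{S.2}
$$
Put $\mu_\tau=\mathbb E[\nabla F(B_1)\mid\mathcal F_\tau]$. The Clark–Ocone formula gives $\operatorname{Var}(F)=\|\mu\|^2\le1$. Define
$$
\mathcal R(b)=\mathbb EF\Big(B_1+\int_0^1b_\tau\,d\tau\Big)-\mathbb EF(B_1)-\langle\mu,b\rangle .
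$$
This functional is linear in $F$, is $2$-Lipschitz in $b$, and vanishes at $b=0$. If $F$ is convex, then $\mathcal R$ is convex and non-negative. Taking $f=uF$ and $b=ua$ in (S.2) yields
$$
K_F(u)=\sup_a\Big\{\frac{\mathcal R(ua)}u-\frac12\|a-\mu\|^2\Big\}. \tag{S.3}
$$

(i) For convex $F$, the ratio $\mathcal R(ua)/u$ is non-decreasing in $u$. It is non-positive for $u<0$ and non-negative for $u>0$. The claim follows from (S.3), with $a=\mu$ giving the lower bound for $u>0$.

(ii) Consider one of the $F_i$. After the approximation, we may assume that $|K_{F_i}(\pm u)|<2\varepsilon^4$. The choice $a=\mu+2b/u$ in (S.3) gives
$$
\mathcal R(u\mu+2b)\le2\varepsilon^4u+2\|b\|^2/u .
$$
Applying (S.3) at $-u$, we find a process $a$ with $\mathcal R(-ua)\le2\varepsilon^4u$ and $\|a-\mu\|\le2\varepsilon^2$. Hence
$$
\mathcal R(-u\mu)\le(2\varepsilon^4+4\varepsilon^2)u .
$$
The process $b$ is the midpoint of $u\mu+2b$ and $-u\mu$. By convexity,
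$$
0\le\mathcal R(b)\le\|b\|^2/u+3\varepsilon^2u\qquad\text{for all }b.
$$
Now let $\mathcal R$ and $\mu$ belong to $F=\sum_ic_iF_i$. By linearity, the same upper bound holds for $|\mathcal R(b)|$. Thus
$$
\frac{|\mathcal R(\varepsilon ua)|}{\varepsilon u}\le\varepsilon\|a\|^2+3\varepsilon\le5\varepsilon+2\varepsilon\|a-\mu\|^2 .
$$
Since $2\varepsilon<1/2$, (S.3) gives $|K_F(\varepsilon u)|\le5\varepsilon$. ∎

### Auxiliary results using Gaussian comparison

Let $W$ be a standard Brownian motion on $[0,\infty)$. For $\lambda>0$, the variable $\sup_y\{W(y)-\lambda y\}$ is exponential with mean $1/(2\lambda)$.

By (4.1), the increments of $\sqrt d\,H$ have smaller variance than those of $\sum_jW_j(s_j)$, where the $W_j$ are independent copies of $W$. For any continuous penalty $\pi$, the Sudakov–Fernique inequality therefore gives
$$
\mathbb E\sup_s\Big\{\sqrt d\,H(s)-\sum_j\pi(s_j)\Big\}\le d\ \mathbb E\sup_{y\ge0}\{W(y)-\pi(y)\}. \tag{S.4}
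$$
In particular, the variable
$$
L_d(\lambda)=\sup_s\Big\{\sqrt d\,H(s)-\lambda\sum_js_j\Big\}
$$
has mean at most $d/(2\lambda)$.

We also use the splitting argument of Guerra and Toninelli (2002). Divide the coordinates into two blocks of sizes $d_1$ and $d_2$. Let $H_1,H_2$ be independent fields of the form (4.1) on these blocks, with distances $\delta_1,\delta_2$. Convexity gives
$$
d\,e^{-\delta}\le d_1e^{-\delta_1}+d_2e^{-\delta_2}, \tag{S.5}
$$
with equality on the diagonal. So Slepian's inequality applies to $\sqrt d\,H$ and $\sqrt{d_1}H_1+\sqrt{d_2}H_2$.

**Lemma S.1.** *Let $h_d(q)=d^{-1/2}\,\mathbb E\max_{\bar s\le q}H(s)$.*

*(i) The limit $h=\lim_dh_d=\sup_dh_d$ exists. It is concave, continuous and non-decreasing on $[0,\infty)$, and $0<h(q)\le\sqrt{2q}$ for $q>0$.*

*(ii) Let $I\subseteq[0,\infty)$ be closed and non-empty. Let $\pi$ be continuous and non-decreasing, with $\pi(q)\ge\lambda q$ for some $\lambda>0$. Then*
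$$
\limsup_d\ d^{-1/2}\,\mathbb E\sup_{\bar s\in I}\{H(s)-\sqrt d\,\pi(\bar s)\}\le\max_{q\in I}\{h(q)-\pi(q)\}.
$$

**Proof.** (i) By (S.4), $h_d(q)\le\inf_\lambda\{1/(2\lambda)+\lambda q\}=\sqrt{2q}$. By (S.5),
$$
d\,h_d\Big(\frac{d_1q_1+d_2q_2}d\Big)\ge d_1h_{d_1}(q_1)+d_2h_{d_2}(q_2).
$$
With $q_1=q_2$, Fekete's lemma gives the limit. With $d_1=d_2$, we obtain midpoint concavity, and hence concavity because $h$ is monotone. Continuity at zero follows from the upper bound. Finally, $h\ge h_1>0$ on $(0,\infty)$.

(ii) Fix $\eta>0$ and let $Z_k=\max_{\bar s\le(k+1)\eta}H(s)$. The supremum in question is at most
$$
\max_k\Big\{\sqrt d\,\big[h((k+1)\eta)-\pi(k\eta)\big]+k\Big\}+\sum_{k\ge0}(Z_k-\mathbb EZ_k-k)_+ ,
$$
where the maximum runs over those $k\ge0$ for which $[k\eta,(k+1)\eta]$ meets $I$. The sum has bounded mean by concentration. Divide by $\sqrt d$, let $d\to\infty$, and then let $\eta\to0$. ∎

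Define
$$
\kappa=\max_{q\ge0}e^{-q/2}h(q)>0 .
$$
The function $\kappa e^{q/2}-h(q)$ is non-negative and strictly convex. It therefore has a unique zero $q_*$, and $q_*>0$. Put
$$
\lambda_*=\tfrac12\kappa e^{q_*/2},\qquad f_*=h(q_*)-\lambda_*q_*,\qquad \omega=e^{-q_*/2}.
$$
The concave function $h$ touches $\kappa e^{q/2}$ from below at $q_*$, so $\lambda_*$ is a supergradient of $h$ there. Lemma S.1(ii) then gives
$$
\limsup_d\ d^{-1}\,\mathbb EL_d(\lambda_*)\le f_* . \tag{S.6}
$$

For $x>0$, consider the Gaussian suprema
$$
A_d^\pm(x)=\sup_s\{\pm H(s)-xe^{\bar s/2}\}.
$$
Their common mean is finite, continuous and strictly decreasing in $x$. For large $d$, it is negative at $x=\kappa'\sqrt d$ if $\kappa'>\kappa$, by Lemma S.1(ii). It is positive if $\kappa'<\kappa$, as one sees by restricting to $\bar s\le q_*$.

Hence, for large $d$, there is a unique $x_d$ such that $A_d^\pm:=A_d^\pm(x_d)$ has mean zero. Moreover, $\kappa_d:=x_d/\sqrt d\to\kappa$.

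**Lemma S.2.** *We have $a_d=x_d+o(1)$ and*
$$
M_d^\pm-a_d-\big\{\omega A_d^\pm\mp\omega^2H(0)\big\}\to0\quad\text{in }L^2 .
$$
*Moreover, the value of $\bar s$ at a maximiser of $\mathbb G$ tends to $q_*$ in probability.*

**Proof.** We start from the identity
$$
\pm\mathbb G(t)-x_d=e^{-\bar s/2}\{\pm H(s)-x_de^{\bar s/2}\}\mp e^{-\bar s}H(0). \tag{S.7}
$$
Given $\eta>0$, choose $\kappa'<\kappa$ such that $h(q)<\kappa'e^{q/2}$ whenever $|q-q_*|\ge\eta$. By Lemma S.1(ii) and concentration, with probability tending to one,
$$
|H(s)|\le\kappa'\sqrt d\,e^{\bar s/2}\qquad\text{whenever }|\bar s-q_*|\ge\eta .
$$
Over these $s$, the suprema of both $\pm\mathbb G(t)-x_d$ and $\pm H(s)-x_de^{\bar s/2}$ tend to $-\infty$ in probability. Since $A_d^\pm=O_p(1)$, only the window $|\bar s-q_*|\le\eta$ matters.

In this window, $|e^{-\bar s/2}-\omega|\le\eta$ and $|e^{-\bar s}-\omega^2|\le\eta$. By (S.7), with probability tending to one,
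$$
\big|M_d^\pm-x_d-\{\omega A_d^\pm\mp\omega^2H(0)\}\big|\le\eta\,\big(|A_d^\pm|+|H(0)|\big).
$$
The difference on the left thus tends to zero in probability. It is uniformly sub-Gaussian around its mean, so it also tends to zero in $L^2$. Taking expectations gives $a_d-x_d\to0$. ∎

### Auxiliary results using the Parisi formula

The aim of this subsection is the following estimate.

**Proposition S.2.** *For every $\varepsilon>0$, there is $m>0$ such that*
$$
\limsup_d\ \big\{K_{A_d^+}(m\sqrt d)-K_{A_d^+}(-m\sqrt d)\big\}<\varepsilon .
$$

We first introduce some notation. Let $W(\tau,y)$ be a Brownian sheet on $[0,1]\times[0,\infty)$, with filtration $(\mathcal F_\tau)$ in the first variable. Write $W(y)=W(1,y)$.

A *scheme* is a step function $\gamma$ that equals $\gamma_l$ on $(\tau_{l-1},\tau_l]$ for $l=0,\dots,k$, where
$$
0=\tau_{-1}<\tau_0<\dots<\tau_k=1,\qquad \gamma_0<\gamma_1<\dots<\gamma_k,\qquad \gamma_l>0\ \text{ for }l\ge1 .
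$$
The first value $\gamma_0$ may have either sign. Put $\bar\gamma=\int_0^1\gamma(\tau)\,d\tau$.

For a random variable $Y_k$, define recursively
$$
Y_{l-1}=\gamma_l^{-1}\log\mathbb E\big[e^{\gamma_lY_l}\mid\mathcal F_{\tau_{l-1}}\big],\qquad \mathcal E_\gamma[Y_k]=Y_{-1},
$$
with the convention that $Y_{-1}=\mathbb EY_0$ if $\gamma_0=0$. For $0\in\mathcal S\subseteq[0,\infty)$, set
$$
P_{\mathcal S}(\gamma,\lambda)=\mathcal E_\gamma\Big[\sup_{y\in\mathcal S}\big\{W(y)-(\lambda+\bar\gamma/2)y\big\}\Big]+\frac12\int_0^1\gamma(\tau)\log\frac1\tau\,d\tau . \tag{S.8}
$$
We omit the subscript when $\mathcal S=[0,\infty)$.

Suppose that $\mathcal S\subseteq[0,4R]$ is finite. The field $\widetilde W(\tau,y)=W(\tau,y)-\frac12W(\tau,4R)$ has covariance $(\tau\wedge\tau')(R-|y-y'|/2)$. At level $l$ of the recursion, the Cameron–Martin formula removes the term $-\frac12W(\cdot,4R)$. In exchange, it produces the drift $-\gamma_l(\tau_l-\tau_{l-1})y/2$ and the constant $\gamma_l(\tau_l-\tau_{l-1})R/2$. Hence
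$$
P_{\mathcal S}(\gamma,\lambda)=\mathcal E_\gamma\Big[\max_{y\in\mathcal S}\big\{\widetilde W(1,y)-\lambda y\big\}\Big]-\frac12\int_0^1\gamma(\tau)(R+\log\tau)\,d\tau . \tag{S.9}
$$

The next lemma is a version of the bound of Guerra (2003); see Talagrand (2007) for its extension to exponential moments. We derive it from Slepian's inequality, which treats both signs at once.

**Lemma S.3.** *Let $\lambda>0$, and let $\gamma$ be a scheme with $\gamma_0=w\ne0$. Then*
$$
\frac1{wd}\log\mathbb Ee^{wL_d(\lambda)}\le P(\gamma,\lambda).
$$

**Proof.** By passing to monotone limits, it suffices to restrict $s$ to $\mathcal S^d$ with $\mathcal S$ finite, and to prove the bound with $P_{\mathcal S}$. Choose $R\ge1-\log\tau_0$ with $\mathcal S\subseteq[0,4R]$.

*Step 1.* We use the cascade of Ruelle (1987). Take a rooted tree of depth $k$ with countably many children at each inner vertex. Independently at each vertex of depth $l-1$, weight the children by the points of a Poisson process with intensity $\gamma_le^{-\gamma_lx}dx$. For a leaf $\ell$, let $u_\ell$ be the sum of the weights along its path.

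Independently of the weights, attach to each vertex of depth $l\ge0$ independent Gaussian increments for the time interval $(\tau_{l-1},\tau_l]$. Let $f$ be a Lipschitz function of the increments along a path, and let $f_\ell$ be its value at the leaf $\ell$. We claim that
$$
w^{-1}\log\mathbb E\exp\Big(w\sup_\ell\,(u_\ell+f_\ell)\Big)=\mathcal E_\gamma[f]+C_\gamma , \tag{S.10}
$$
where $C_\gamma$ is finite and depends only on $\gamma$.

To see this, add independent copies of a variable $Z$ to the points of the Poisson process with parameter $\gamma_l$. The maximum then has the law of
$$
\gamma_l^{-1}\log\mathbb Ee^{\gamma_lZ}+G/\gamma_l ,
$$
where $G$ is standard Gumbel. Moreover, $\mathbb Ee^{\gamma_{l-1}G/\gamma_l}<\infty$ because $\gamma_{l-1}<\gamma_l$. Induction from the leaves to the root gives (S.10).

*Step 2.* For two leaves, let $\tau=\tau_l$, where $l$ is the depth of their last common ancestor. Summing increments along paths, construct independent fields $\widetilde W_1,\dots,\widetilde W_d$ and $N$, also independent of $H$, with
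$$
\operatorname{Cov}\big(\widetilde W_j(\ell,y),\widetilde W_j(\ell',y')\big)=\tau\big(R-|y-y'|/2\big),
$$
$$
\operatorname{Cov}(N_\ell,N_{\ell'})=d\,\tau(R+\log\tau-1).
$$
The field $N$ exists because $\tau(R+\log\tau-1)$ is non-negative and increasing on $[\tau_0,1]$.

Now compare the fields
$$
\sqrt d\,H(s)+N_\ell\qquad\text{and}\qquad\sum_j\widetilde W_j(\ell,s_j).
$$
Both have variance $dR$. The covariance of the first minus that of the second is
$$
d\,\big\{e^{-\delta}-\tau(1-\delta-\log\tau)\big\}\ge0,
$$
because $e^{-\delta}$ lies above its tangent at $\delta=-\log\tau$.

Add $u_\ell-\lambda\sum_js_j$ to both fields. By Slepian's inequality, applied conditionally on the weights, the supremum of the first is stochastically smaller than that of the second. The functional $w^{-1}\log\mathbb Ee^{w\,\cdot}$ is monotone for either sign of $w$, and $\mathcal E_\gamma$ is additive over independent fields. So (S.10) gives
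$$
w^{-1}\log\mathbb Ee^{wL_d(\lambda)}+\frac d2\int_0^1\gamma(\tau)(R+\log\tau)\,d\tau\le d\,\mathcal E_\gamma\Big[\max_{y\in\mathcal S}\{\widetilde W(1,y)-\lambda y\}\Big].
$$
By (S.9), this is the claim. ∎

For the converse direction we quote the Parisi formula for convex vector spin models. It is proved in Chen and Mourrat (2025, Theorem 1.1 and Section 8), extending Talagrand (2006) and Panchenko (2018). We need the following special case.

**Parisi formula.** *Let $\nu$ be a non-zero finite measure with finite support in $\{\phi\in\mathbb R^D:|\phi|^2=R\}$. Let $\xi$ be an entire function with non-negative Taylor coefficients that is convex on $\mathbb R$. Let $\mathcal H_d$ be a centred Gaussian field with covariance $d\,\xi(d^{-1}\sum_j\phi_j\cdot\phi_j')$. Then, for $\beta>0$,*
$$
\lim_d\frac1d\,\mathbb E\log\int e^{\beta\mathcal H_d}\,d\nu^{\otimes d}=\inf\Big\{\mathbb EQ_0-\frac{\beta^2}2\sum_{l=1}^k\zeta_l\int_{r_{l-1}}^{r_l}r\,\xi''(r)\,dr\Big\}.
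$$
*The infimum is over $k\ge0$, $0\le r_0<\dots<r_k=R$ and $0<\zeta_1<\dots<\zeta_k\le1$. The $Q_l$ are defined by*
$$
Q_k=\log\int e^{\beta(z_0+\dots+z_k)\cdot\phi}\,d\nu(\phi),\qquad Q_{l-1}=\zeta_l^{-1}\log\mathbb E_{z_l}e^{\zeta_lQ_l},
$$
*where the $z_l$ are independent centred Gaussian vectors and $z_0+\dots+z_l$ has covariance $\xi'(r_l)I_D$.*

The general theorem involves matrix-valued paths and a self-overlap correction. In the present case the correction is constant, and the functional depends on a path only through its trace. By Jensen's inequality, traces above $R$ do not lower the infimum.

**Lemma S.4.**

*(i) Let $\lambda>0$ and $\gamma_0=0$. The variable $Y_0$ in the recursion defining $P(\gamma,\lambda)$ satisfies*
$$
0\le Y_0\le\mathbb E\Big[\sup_y\{W(y)-\lambda y\}\ \Big|\ \mathcal F_{\tau_0}\Big].
$$

*(ii) We have $\inf\{P(\gamma,\lambda_*):\gamma_0=0\}\le f_*$.*

**Proof.** *Step 1.* Let $\mathcal S$ be finite and $\gamma_0=0$. For $y\in\mathcal S$, write $W(\tau,y)=B_\tau\cdot e_y$. Here $e_y=1_{[0,y]}\in L^2$, and $B$ is a standard Brownian motion in the span of these vectors. For Lipschitz $f$, the multilevel form of (S.2) is
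$$
\mathcal E_\gamma[f(B_1)]=\sup_a\ \mathbb E\Big[f\Big(B_1+\int_0^1\gamma\,a\,d\tau\Big)-\frac12\int_0^1\gamma\,|a|^2\,d\tau\Big].
$$
It follows from Itô's formula on each level, as in Auffinger and Chen (2015).

Take for $f$ the maximum in (S.8). Since $|e_y|^2=y$, completing the square shows that the first term of (S.8) equals
$$
\sup_{V,a}\ \mathbb E\Big[W(V)-\lambda V-\frac12\int_0^1\gamma(\tau)\,|e_V-a_\tau|^2\,d\tau\Big],
$$
where $V$ ranges over $\mathcal S$-valued $\mathcal F_1$-measurable variables.

The same formula, applied conditionally on $\mathcal F_{\tau_0}$, represents $Y_0$. Dropping the integral gives the upper bound in (i), and $V=0$, $a=0$ gives the lower bound. Monotone convergence extends both bounds to $\mathcal S=[0,\infty)$.

For given $V$, the optimal control is $a_\tau=\mathbb E[e_V\mid\mathcal F_\tau]$. Let $V_\tau'$ be a conditionally independent copy of $V$ given $\mathcal F_\tau$. The first term of (S.8) then becomes
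$$
\sup_V\Big\{\mathbb E[W(V)-\lambda V]-\frac14\int_0^1\gamma(\tau)\,\mathbb E|V-V_\tau'|\,d\tau\Big\}. \tag{S.11}
$$

*Step 2.* We show that for each $\epsilon>0$ there is a finite $\mathcal S$ with
$$
P(\gamma,\lambda)\le P_{\mathcal S}(\gamma,\lambda)+\epsilon\qquad\text{for all schemes with }\gamma_0=0. \tag{S.12}
$$
Let $V$ take finitely many values and give a non-negative value in (S.11). Then
$$
\lambda\,\mathbb EV\le\mathbb EW(V)\le1/\lambda+\lambda\,\mathbb EV/2,
$$
so $\mathbb EV\le2/\lambda^2$.

Let $\mathcal S=\{0,\eta,2\eta,\dots,b\}$, where $b$ is a multiple of $\eta$. For $\vartheta\in[0,1)$, replace $V$ by
$$
\eta\,\big\lfloor(V\wedge b)/\eta+\vartheta\big\rfloor\in\mathcal S .
$$
On average over $\vartheta$, this rounding preserves the mean of $V\wedge b$. It also preserves the distance between any two truncated values. The averaged integral in (S.11) therefore does not increase.

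The averaged loss in the first term of (S.11) is at most
$$
\mathbb E\Big[1(V>b)\sup_{y\ge0}\{W(b+y)-W(b)-\lambda y\}\Big]+\mathbb E\sup_{y,y'\le b,\ |y-y'|\le\eta}|W(y)-W(y')| .
$$
By the Cauchy–Schwarz and Markov inequalities, the first expectation is at most $\lambda^{-2}b^{-1/2}$. Choose $b$ large and then $\eta$ small. For some $\vartheta$, the total loss is then at most $\epsilon$. Since $P$ is the increasing limit of its versions on finite sets, (S.12) follows.

*Step 3.* For this $\mathcal S\subseteq[0,4R]$, choose vectors $\phi(y)$ with $\phi(y)\cdot\phi(y')=R-|y-y'|/2$. By (4.1), the field $\sqrt d\,H$ on $\mathcal S^d$ is of the type in the Parisi formula, with $\xi(r)=e^{r-R}$.

Give $\phi(y)$ the mass $e^{-\beta\lambda y}$, and substitute
$$
\tau_l=e^{r_l-R},\qquad \gamma_l=\beta\zeta_l,\qquad \gamma_0=0 .
$$
A sum of exponentials is at least its largest term. By (S.9), the expression inside the infimum is therefore at least $\beta P_{\mathcal S}(\gamma,\lambda)$. The expression under the limit is at most $\beta\,\mathbb EL_d(\lambda)/d+\log|\mathcal S|$. Dividing by $\beta$ and letting $\beta\to\infty$, we obtain
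$$
\inf_{\gamma:\,\gamma_0=0}P_{\mathcal S}(\gamma,\lambda)\le\liminf_d\ \mathbb EL_d(\lambda)/d .
$$
Together with (S.12) and (S.6), this proves (ii). ∎

**Proof of Proposition S.2.** Fix a large integer $J$, and put $m_j=J^{-j}$. Constants below do not depend on $J$ or on the scheme.

*Step 1.* By Lemma S.4(ii), there is a scheme $\gamma$ with $\gamma_0=0$ and
$$
P(\gamma,\lambda_*)\le f_*+m_{J+1}.
$$
The sets $\{\tau:m_{j+1}<\gamma(\tau)\le m_j\}$, $1\le j\le J$, are disjoint. One of them has length at most $1/J$, and we put $m=m_j$ for this $j$.

Write $\{\gamma\le m\}=(0,\tau^\circ]$. Then
$$
\Delta:=\int_0^{\tau^\circ}\gamma(\tau)\,d\tau\le2m/J .
$$
For $w\in\{-m,0,m\}$, let $\gamma^w$ equal $w$ on $(0,\tau^\circ]$ and $\gamma$ elsewhere. This is again a scheme. Put
$$
\lambda^w=\lambda_*+(\Delta-w\tau^\circ)/2 ,
$$
which is positive for large $J$.

With this choice, the terminal variable in (S.8) is the same for $(\gamma^w,\lambda^w)$ and for $(\gamma,\lambda_*)$. All these recursions thus have a common value $Y$ at time $\tau^\circ$. Since $\gamma\ge0$, Jensen's inequality gives
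$$
P(\gamma^0,\lambda^0)\le P(\gamma,\lambda_*)\le f_*+m/J .
$$
Lemma S.4(i) and $\lambda^0\ge\lambda_*$ imply that $Y\ge0$ and $\mathbb Ee^{\lambda_*Y}\le2$. Consequently,
$$
w^{-1}\log\mathbb Ee^{wY}=\mathbb EY+\tfrac w2\operatorname{Var}(Y)+O(w^2),
$$
with a uniform remainder. As $m\le1/J$, we obtain for $w=\pm m$ that
$$
P(\gamma^w,\lambda^w)\le f_*+\frac w2\Big\{\operatorname{Var}(Y)+\int_0^{\tau^\circ}\log\frac1\tau\,d\tau\Big\}+\frac{Cm}J . \tag{S.13}
$$

*Step 2.* For $\lambda,\kappa'>0$, define
$$
c(\lambda,\kappa')=\min_{q\in\mathbb R}\{\kappa'e^{q/2}-\lambda q\}=2\lambda\log\frac{e\kappa'}{2\lambda}.
$$
This gives the pathwise bound
$$
\sqrt d\,A_d^+\le L_d(\lambda)-d\,c(\lambda,\kappa_d).
$$
Moreover, $c(\lambda_*,\kappa)=f_*$ and $\partial_\lambda c(\lambda_*,\kappa)=-q_*$. Hence
$$
c(\lambda^w,\kappa)=f_*+wq_*\tau^\circ/2+O(m/J).
$$
Apply the pathwise bound with $\lambda=\lambda^w$, followed by Lemma S.3 and (S.13). For $w=\pm m$, this yields
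$$
\limsup_d\ \frac1{wd}\log\mathbb Ee^{w\sqrt d\,A_d^+}\le\frac w2\Big\{\operatorname{Var}(Y)+\int_0^{\tau^\circ}\log\frac1\tau\,d\tau-q_*\tau^\circ\Big\}+\frac{Cm}J .
$$
The expression in braces does not depend on the sign of $w$. Add the two inequalities and divide by $m$. Since $\mathbb EA_d^+=0$, we get
$$
\limsup_d\ \big\{K_{A_d^+}(m\sqrt d)-K_{A_d^+}(-m\sqrt d)\big\}\le2C/J .
$$
It remains to take $J$ large. ∎

### Auxiliary results on the covariance matrix

**Lemma S.5.** *The sequences $\operatorname{Var}(A_d^+)$ and $\operatorname{Cov}(A_d^+,A_d^-)$ converge.*

**Proof.** For $\theta\in[-1,1]$, let $H^\theta=\theta H+\sqrt{1-\theta^2}\,H'$, where $H'$ is an independent copy of $H$. Define $A_d^\theta(x)$ and $A_d^\theta$ like $A_d^+(x)$ and $A_d^+$, with $H^\theta$ in place of $H$.

Fix $\theta\in[0,1]$ and $w>0$, and put
$$
\Lambda_d(y)=\log\mathbb E\exp\Big(-w\sqrt d\,\big\{A_d^+(e^y\sqrt d)+A_d^\theta(e^y\sqrt d)\big\}\Big).
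$$
Since $\theta\ge0$, the comparison (S.5) also holds for the cross-covariances of $(H,H^\theta)$. In addition, $e^{y+\bar s/2}$ is jointly convex in $(y,\bar s)$.

Let $y=(d_1y_1+d_2y_2)/d$. By Slepian's inequality, the joint distribution function of the two suprema, multiplied by $\sqrt d$, is at most that of the sum of the two independent block versions. Integrating against $w^2e^{-w(x+x')}\,dx\,dx'$ gives
$$
\Lambda_d(y)\le\Lambda_{d_1}(y_1)+\Lambda_{d_2}(y_2).
$$
Jensen's inequality and (S.4) bound $\Lambda_d(y)/d$ from below. By Fekete's lemma, it converges to a finite limit. This limit is monotone and midpoint convex in $y$, hence continuous. Each $\Lambda_d$ is also monotone, so $\Lambda_d(\log\kappa_d)/d$ converges.

Now let $F_d=-(A_d^++A_d^\theta)/2$, and fix $\varepsilon\in(0,1/4)$. Propositions S.2 and 4.1(ii) provide $m>0$ such that $|K_{F_d}(\varepsilon m\sqrt d)|\le5\varepsilon$ for large $d$. With $w=\varepsilon m/2$, this reads
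$$
\Big|\frac{\Lambda_d(\log\kappa_d)}{\varepsilon^2m^2d}-\frac12\operatorname{Var}(F_d)\Big|\le5\varepsilon .
$$
As $\varepsilon$ is arbitrary, $\operatorname{Var}(F_d)$ converges. The case $\theta=1$ gives the convergence of $\operatorname{Var}(A_d^+)$. It follows that $\operatorname{Cov}(A_d^+,A_d^\theta)$ converges for every $\theta\in[0,1]$.

The Wiener chaos expansion gives
$$
\operatorname{Cov}(A_d^+,A_d^\theta)=\sum_{k\ge1}p_{d,k}\,\theta^k,\qquad p_{d,k}\ge0,\qquad\sum_kk\,p_{d,k}\le1 .
$$
The last bound holds because $A_d^+$ is $1$-Lipschitz in the underlying white noise. These power series are uniformly bounded and $1$-Lipschitz on the closed unit disc. By Vitali's theorem, they converge on the whole closed disc. The choice $\theta=-1$ completes the proof. ∎

The last lemma supplies the anti-concentration.

**Lemma S.6.** *We have $\liminf_d\operatorname{Var}(M_d^+)>0$ and $\liminf_d\operatorname{Var}(M_d^+-M_d^-)>0$.*

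**Proof.** Almost surely $M_d^+>0$. On $\{v(t)>0\}$, distinct points give non-degenerate increments of $\mathbb G$. The maximiser $t^*$ is therefore almost surely unique (Kim and Pollard, 1990, Lemma 2.6). Let $s$ be the corresponding point of $[0,\infty)^d$. Its coordinates are exchangeable.

*Step 1.* We show that $\liminf_d\mathbb E(s_1\wedge1)>0$. By Lemma S.2, $\bar s\to q_*$ and $H(s)/\sqrt d\to h(q_*)$ in probability.

Take $\pi(y)=\lambda y+b(y\wedge1)$ with $\lambda=h(q_*)/(4q_*)$. By dominated convergence, we can fix $b$ so large that
$$
\mathbb E\sup_y\{W(y)-\pi(y)\}\le h(q_*)/4 .
$$
Then (S.4) and concentration give
$$
\frac bd\sum_j(s_j\wedge1)\ge\frac{H(s)}{\sqrt d}-\lambda\bar s-\frac{h(q_*)}4-o_p(1)=\frac{h(q_*)}2-o_p(1).
$$
The claim follows by exchangeability.

*Step 2.* By Gaussian integration by parts, the projection of $M_d^+$ onto the first Wiener chaos has kernel $\mathbb E[1_{[0,t^*]}-v(t^*)]$. Let $s'$ be an independent copy of $s$. The variance of this projection is
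$$
p_d=\mathbb E\Big[e^{-\bar s-\bar s'}\Big\{\exp\Big(\frac1d\sum_js_j\wedge s_j'\Big)-1\Big\}\Big].
$$
The expression in braces is at least $d^{-1}\sum_j(s_j\wedge1)(s_j'\wedge1)$, which lies in $[0,1]$. Hence
$$
p_d\ge e^{-2q_*}\{\mathbb E(s_1\wedge1)\}^2-o(1),
$$
and Step 1 gives $\liminf_dp_d>0$.

The variable $M_d^-$ arises from $M_d^+$ by changing the sign of the noise. Its first-chaos projection is therefore the negative of that of $M_d^+$. Thus $\operatorname{Var}(M_d^+)\ge p_d$ and $\operatorname{Var}(M_d^+-M_d^-)\ge4p_d$. ∎

### Proof of Theorem 4.1

Fix $u>0$. For any $m>0$, we have $u\le m\sqrt d$ when $d$ is large. Proposition S.2 and the monotonicity in Proposition 4.1(i) therefore give
$$
K_{A_d^+}(u)-K_{A_d^+}(-u)\to0 .
$$
The same holds for $A_d^-$, which has the same law, and for the normal variable $H(0)$.

Let $F_d=c_1A_d^++c_2A_d^-+c_3H(0)$ with $\sum_i|c_i|\le1$. For $x>0$, apply Proposition 4.1(ii) with $u=x/\varepsilon$ and let $\varepsilon\to0$. This yields
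$$
\log\mathbb Ee^{xF_d}-\tfrac12x^2\operatorname{Var}(F_d)\to0 . \tag{S.14}
$$

The pinned sheet $\mathbb G$ is independent of $H(0)=\mathbb B(1,\dots,1)$. Lemma S.2 thus implies that $\operatorname{Cov}(A_d^\pm,H(0))\to\pm\omega$. Together with Lemma S.5, this shows that the covariance matrix of $(A_d^+,A_d^-,H(0))$ converges. By (S.14), the joint moment generating function converges everywhere to that of a centred normal vector.

Lemma S.2 transfers both the limit law and the convergence of covariances to $(M_d^+-a_d,\,M_d^--a_d)$. It also gives $a_d=(\kappa+o(1))\sqrt d$. The two limiting variances are equal by symmetry. Lemma S.6 shows that $\sigma^2>0$ and $2\sigma^2(1-\rho)>0$, so $\rho<1$. ∎
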